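\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{Atheorem}{Theorem}
\renewcommand{\theAtheorem}{\Alph{Atheorem}}

\def\CC{\mathbf{C}}
\def\OO{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\MM{\mathcal{M}}
\def\mm{\mathfrak{m}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SI{\mathrm{SI}}
\def\sEnd{\mathcal{E}nd}
\def\sHom{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\title{Effective embeddings of moduli spaces by theta functions}
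\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the theta functions of level $m$ embed the moduli space of
semistable bundles of rank $r$ on a smooth complex projective curve
whenever $m>(r+2)^2/4$. Esteves and Popa had shown that for
$m\geq r^2+r$ one obtains an injection which is an immersion on the
stable locus, leaving open the behavior at the singular points. We prove
a parallel theorem for moduli of quiver representations, with a bound
that does not involve the arrows. Tangent vectors at a singular point
are detected by theta functions that vanish there to high order.
\end{abstract}

\maketitle

\section{Introduction}
Let $C$ be a smooth complex projective curve of genus $g\geq 2$, and
$U=U_C(r,d)$ the moduli space of semistable vector bundles on $C$ of
rank $r$ and degree $d$. Its points are the isomorphism classes of
polystable bundles. Write $d/r=d_1/r_1$ in lowest terms, and fix a line
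bundle $D$ of degree $d_1-r_1(g-1)$. We say that a vector bundle $G$ has
\emph{level $m$} if it has rank $mr_1$ and determinant $D^m$. For such a
bundle the locus
\[
  \{E\in U : \Hom(G,E)\neq 0\}
\]
is the zero set of a section $\theta_G$ of $\Theta^m$, where $\Theta$ is
an ample line bundle depending only on $D$. We call $\theta_G$ a
\emph{theta function of level $m$}. On the subvariety $SU_C(r,\Lambda)$
of bundles with determinant $\Lambda$, the bundle $\Theta$ restricts to
the ample generator $\mathcal L$ of the Picard group \cite{DN}.

This paper answers the question of how large a level is needed to embed
$U$, with a bound in terms of the rank alone.

\begin{Atheorem}\label{thm:a}
If $m>(r+2)^2/4$, then the theta functions of level $m$ define a closed
embedding of $U_C(r,d)$. In particular, $\Theta^m$ is very ample on
$U_C(r,d)$ and $\mathcal L^m$ is very ample on $SU_C(r,\Lambda)$.
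\end{Atheorem}

For $r=1$ this recovers the theorem of Lefschetz that $\Theta^3$ is very
ample on the Jacobian. In higher rank, two lines of work precede it. The
first is qualitative. Faltings \cite{Fa} showed that theta functions of
large level have no common zero, Esteves \cite{Es} studied the points
and tangent vectors that they separate, and \'Alvarez-C\'onsul and King
\cite{AK} proved that they eventually embed $U$.

The second line asks for explicit levels. After work of Le Potier
\cite{LeP} and Popa \cite{Po}, Popa and Roth \cite{PR} obtained base
point freeness from level $r^2/4$ on. Esteves and Popa \cite{EP} proved
that for $m\geq r^2+r$ the series $|\Theta^m|$ separates points and is
an immersion on the stable locus. Their theorem does not cover tangent
vectors at strictly semistable points, which is where $U$ is singular.
Much sharper statements hold in rank two \cite{BV,vGI}, and
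Castelnuovo--Mumford regularity gives bounds that grow with $\dim U$.
To our knowledge, no bound for very ampleness that is independent of the
genus was known in general rank. Theorem~\ref{thm:a} supplies one. It
also lowers the bound of \cite{EP} by a factor tending to four, so that
it has the same leading term as the bound of \cite{PR}.

The same method applies to quivers. Let $Q$ be a quiver without oriented
cycles, $\beta$ a dimension vector, and $\sigma$ an integral weight with
$\sum_i\sigma_i\beta_i=0$. King's moduli space \cite{Ki} is
$\MM(Q,\beta,\sigma)=\operatorname{Proj}\bigoplus_m\SI(Q,\beta)_{m\sigma}$,
where $\SI(Q,\beta)_{m\sigma}$ is the space of semi-invariants of weight
$m\sigma$.

\begin{Atheorem}\label{thm:b}
The semi-invariants of weight $m\sigma$ define a closed embedding of
$\MM(Q,\beta,\sigma)$ whenever
\[
  m>\frac14\max\Big\{\sum_{\sigma_i>0}\beta_i^2,\ \sum_{\sigma_j<0}\beta_j^2\Big\}.
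\]
\end{Atheorem}

Effective base point freeness on these spaces is studied in
\cite{DM1,Bel}. The basic example is that of tuples of $n$-by-$n$
matrices under left and right multiplication. There the generation
theorem of Derksen and Makam \cite{DM1} involves weights up to $n^5$,
while Theorem~\ref{thm:b} gives an embedding in every weight greater
than $n^2/4$. In Section~\ref{sec:matrix} we deduce a cubic degree bound
for separating matrix semi-invariants. We also show that weight at least
$n$ is necessary once there are $2n$ matrices. We do not know whether
the optimal bounds in Theorems~\ref{thm:a} and~\ref{thm:b} are linear.

The difficulty at a singular point is that a tangent vector need not
come from a first order deformation. Near such a point both moduli
spaces look like a quotient $X/\!/A$, where $X$ is the space of
representations of a quiver $\Gamma$ with some dimension vector $(n_a)$,
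and $A=\prod_a\GL_{n_a}$. Here $\Gamma$ may have loops and cycles. For
$x,y\in X$ let $x*y$ be the endomorphism of $\bigoplus_a\Mat_{n_a}$
given by
\[
  \big((x*y)u\big)_b=\sum_{\gamma:a\to b}x_\gamma\,u_a\,y_\gamma^{T},
\]
the sum over arrows ending at $b$. We control tangent vectors to
$X/\!/A$ through the following elementary statement, which may be
familiar to specialists in matrix invariants.

\begin{Atheorem}\label{thm:c}
As $y$ ranges over a Zariski dense subset of $X$, the homogeneous
components of the polynomials $x\mapsto\det(1+x*y)$ generate the algebra
$\CC[X]^A$.
\end{Atheorem}

Most of our work goes into showing that, for general $y$, the form
$\det(t+x*y)$ is the leading term of a one-parameter family of theta
functions of level $m$. Reading off leading terms from cup products goes
back to Kempf \cite{Ke}, and our dimension count is of the kind used for
base point freeness in \cite{LeP,Po,PR}. The new step is to apply this
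count to $\Hom(G,E)$ and to its Serre dual at once, and to compare the
two inside the conormal space of a Brill--Noether locus. That comparison
also separates points. For linear matrix pencils, results recovering a
representation from its determinantal hypersurfaces appear in
\cite{HKV}.

\tableofcontents

\section{Background on theta functions}\label{sec:background}
We work over $\CC$ and write $K$ for the canonical bundle of $C$.
References for this section are \cite{DN} and \cite[Chapters 2, 4
and~8]{HL}. Serre duality gives a perfect pairing $\langle\ ,\ \rangle$
between $\Ext^1(G,E)$ and $\Hom(E,G\otimes K)$. We write
$\chi(G,E)=\dim\Hom(G,E)-\dim\Ext^1(G,E)$. If $G$ has level $m$, then
Riemann--Roch gives, for any coherent sheaf $I$,
\begin{equation}\label{eq:chi}
  \chi(G,I)=-m\,\delta(I),\qquad\text{where }\delta(I)=d_1\rk I-r_1\deg I .
\end{equation}

Suppose that $G$ and $E$ move in families of vector bundles over a
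smooth variety. Near a given point, the cohomology of $\sHom(G,E)$ is
computed, compatibly with base change, by a matrix of functions
\[
  M:\Hom(G,E)\otimes\OO\longrightarrow\Ext^1(G,E)\otimes\OO
\]
that vanishes at the point. Its derivative along a tangent vector with
Kodaira--Spencer classes $\tau\in\Ext^1(G,G)$ and $x\in\Ext^1(E,E)$ is
\begin{equation}\label{eq:derivative}
  \phi\longmapsto x\phi-\phi\tau .
\end{equation}
When $G$ has level $m$ and $E$ is semistable of slope $d/r$, the matrix
is square, and $\det M$ agrees with $\theta_G(E)$ up to a unit. Up to
units, it is multiplicative for direct sums in $E$.

For a family $(G_b)_{b\in B}$ of bundles of level $m$ over a smooth
variety, the theta functions fit together into a section of a line
bundle on $U\times B$. By the seesaw principle we may therefore write,
locally on $B$,
\begin{equation}\label{eq:seesaw}
  \theta_{G_b}=\sum_i c_i(b)\,s_i ,
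\end{equation}
where the $c_i$ are regular functions and the $s_i$ are a basis for the
span of all theta functions of level $m$.

We call the family \emph{versal} if $B$ is smooth and irreducible and
the Kodaira--Spencer map $v\mapsto\tau_v$ sends $T_bB$ onto
$H^1(\sEnd_0G_b)$ for every $b$. Here $\sEnd_0$ denotes traceless
endomorphisms. The stack of vector bundles with fixed determinant is
smooth, so every bundle of level $m$, semistable or not, belongs to a
versal family.

Let $E=\bigoplus_a\CC^{n_a}\otimes E_a$ be polystable, with the $E_a$
stable and pairwise non-isomorphic. Then
$\End E=\bigoplus_a\Mat_{n_a}$ and $A=\Aut E=\prod_a\GL_{n_a}$. The
space $X=\Ext^1(E,E)$ is the space of representations, of dimension
vector $(n_a)$, of the quiver with $\dim\Ext^1(E_a,E_b)$ arrows from $a$
to $b$. A nonzero subsheaf of $E$ with the same slope as $E$ is a direct
summand, of the form $\bigoplus_aV_a\otimes E_a$ for subspaces
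$V_a\subset\CC^{n_a}$.

We use two further results. The first is a consequence of Luna's slice
theorem.

\begin{proposition}[see \cite{La}]\label{prop:luna}
Let $E\in U$ be polystable. There is a smooth variety $Y$ with an
$A$-action, a fixed point $0$, and a family of semistable bundles on $Y$
with fiber $E$ at $0$, such that the Kodaira--Spencer map identifies
$T_0Y$ equivariantly with $X$ and $Y/\!/A\to U$ is \'etale at $0$. In
particular $\widehat\OO_{U,E}\cong\CC[[X]]^A$.
\end{proposition}

\begin{theorem}[Popa, Roth \cite{PR}]\label{thm:PR}
Let $E$ be a vector bundle of rank $s$ on $C$, let $0<k\leq s$, and let
$e_k$ be the largest degree of a subsheaf of $E$ of rank $k$. The Quot
scheme of subsheaves of $E$ of rank $k$ and degree $e$ has dimension at
most $k(s-k)+s(e_k-e)$.
\end{theorem}

\section{Determinantal generators for quiver invariants}
Let $X$ and $A$ be as in Theorem~\ref{thm:c}, and let
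$\mm\subset\CC[X]^A$ be the ideal of invariants without constant term.
By the theorem of Le Bruyn and Procesi \cite{LP}, $\CC[X]^A$ is
generated by the traces $\tr w(x)$ of the closed paths $w$ in $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:c}]
By Newton's identities, the algebra generated by the components of
$\det(1+x*y)$ contains
\[
  \tr\,(x*y)^k=\sum_{|w|=k}\tr w(x)\,\tr w(y)
\]
for every $k\geq1$, the sum over closed paths of length $k$. We show
that, as $y$ varies, these polynomials span the same space as the
$\tr w(x)$ with $|w|=k$.

Let $\ell$ be a linear functional on polynomials of degree $k$ that
kills all of them. Then $\sum_w\ell(\tr w)\tr w$ vanishes on a dense
subset of $X$, so it is the zero polynomial. Apply to it the linear
functional $f\mapsto\overline{\ell(\bar f)}$. Each $\tr w$ has integer
coefficients, so we obtain $\sum_w|\ell(\tr w)|^2=0$. Hence $\ell$ kills
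every $\tr w$.
\end{proof}

A tangent vector to $X/\!/A$ at the origin is a linear functional
$\partial$ on $\CC[X]^A$ that kills $1$ and $\mm^2$. It vanishes in all
large degrees, so it extends to $\CC[[X]]^A$. Applying it to the
coefficient of each power of $t$ gives a map
$\partial:\CC[[X]]^A[[t]]\to\CC[[t]]$.

\begin{proposition}\label{prop:criterion}
Let $\partial\neq0$ be a tangent vector at the origin. There is a dense
open set of $y\in X$ with the following property. If the lowest
homogeneous part of $\vartheta\in\CC[[X]]^A[[t]]$ is a nonzero multiple
of $\det(t+x*y)$, then $\partial\vartheta\neq0$.
\end{proposition}

\begin{proof}
Let $k$ be the largest degree in which $\partial$ is nonzero. By
Theorem~\ref{thm:c}, for $y$ in a dense open set, $\partial$ does not
kill the degree $k$ component of $\det(1+x*y)$. The hypothesis on
$\vartheta$ lets us write
\[
  \frac{\vartheta(x,t)}{\vartheta(0,t)}=1+\sum_{l\geq1}t^{-l}f_l(x,t),
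  \qquad 1+\sum_{l\geq1}f_l(x,0)=\det(1+x*y),
\]
where $f_l$ is a power series in $t$ whose coefficients are invariants
of degree $l$. Hence
$\partial\vartheta/\vartheta(0,t)=\sum_{l\leq k}t^{-l}\,\partial f_l$.
The coefficient of $t^{-k}$ in this Laurent series is
$\partial f_k(x,0)$, which is nonzero.
\end{proof}

\section{Test bundles for a polystable bundle}\label{sec:test}
In this section and the next we assume that $m>(r+2)^2/4$. We use this
only through the inequalities
\begin{equation}\label{eq:m}
  m>r^2/4+r\qquad\text{and}\qquad mr_1>2r .
\end{equation}
Throughout the section $E=\bigoplus_a\CC^{n_a}\otimes E_a$ is a nonzero
polystable bundle of slope $d/r$ and rank at most $r$. If $G$ has level
$m$ then $\chi(G,E_a)=0$, so $\Hom(G,E_a)$ and $\Hom(E_a,G\otimes K)$
have the same dimension.

A \emph{test triple} $(G,p,q)$ for $E$ consists of a bundle $G$ of level
$m$, a surjection $p:G\to E$ and a subbundle inclusion
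$q:E\to G\otimes K$, such that
\[
  \Hom(G,E)=(\End E)\,p,\qquad \Hom(E,G\otimes K)=q\,(\End E).
\]
The composite $pq$ lies in $\Hom(E,E\otimes K)$, the dual of
$\Ext^1(E,E)$. We will show that test triples exist in abundance.

\begin{theorem}\label{thm:test}
There are a versal family $(G_b)_{b\in B}$ and a smooth irreducible
locally closed $Z\subset B$, along which $\dim\Hom(G_b,E)$ is constant,
with the following properties.
\begin{enumerate}
\item For general $b\in Z$ and general $p$ and $q$, $(G_b,p,q)$ is a
  test triple. Moreover $\codim Z=\dim\End E$.
\item The composites $pq$ of these test triples are Zariski dense in
  $\Hom(E,E\otimes K)$.
\end{enumerate}
\end{theorem}

Fix for now any versal family. For a vector bundle $I$, let $\HH(I)$ be
the scheme of pairs $(b,\phi)$ with $\phi\in\Hom(G_b,I)$.

\begin{proposition}\label{prop:smooth}
Suppose that $\rk I\leq r$ and that $\phi:G_b\to I$ is surjective. Then
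$v\mapsto\phi\tau_v$ maps $T_bB$ onto $\Ext^1(G_b,I)$, and $\HH(I)$ is
smooth of dimension $\dim B-m\,\delta(I)$ at $(b,\phi)$.
\end{proposition}

\begin{proof}
The kernel of $\phi$ is a nonzero subbundle, so composition with $\phi$
is a surjection of sheaves $\sEnd_0G_b\to\sHom(G_b,I)$. On a curve it
induces a surjection on $H^1$, which proves the first claim. Locally
$\HH(I)$ is the subscheme of $B\times\Hom(G_b,I)$ defined by $M\phi=0$.
By \eqref{eq:derivative} these equations have independent differentials,
and \eqref{eq:chi} gives the dimension.
\end{proof}

\begin{proposition}\label{prop:bad}
The pairs $(b,\phi)\in\HH(E)$ for which $\im\phi$ is not a direct
summand of $E$ form a constructible set of dimension less than $\dim B$.
\end{proposition}

\begin{proof}
These are the pairs for which $\delta=\delta(\im\phi)$ is at least $1$.
Partition $\HH(E)$ into finitely many irreducible locally closed
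subvarieties over which the cokernel of the universal map is flat. On
each piece $\im\phi$ has constant rank $k$ and degree $e$, and we get a
morphism to the corresponding Quot scheme. Consider a piece with
$\delta\geq1$. The fiber over $I$ consists of surjections onto $I$, so
it has dimension at most $\dim B-m\delta$ by
Proposition~\ref{prop:smooth}. Semistability of $E$ gives
$r_1e_k\leq d_1k$, and hence $e_k-e\leq\delta$. By Theorem~\ref{thm:PR}
and \eqref{eq:m}, the Quot scheme has dimension at most
$r^2/4+r\delta<m\delta$.
\end{proof}

Let $Z\subset B$ be smooth, irreducible and locally closed, with each
$\dim\Hom(G_b,E_a)$ constant along $Z$. Then the spaces $\Hom(G_b,E)$
and $\Hom(E,G_b\otimes K)$ form vector bundles on $Z$, whose formation
commutes with base change. The next two propositions concern such a $Z$.

\begin{proposition}\label{prop:general}
Suppose that for $b\in Z$ we have $\dim\Hom(G_b,E)\geq\codim Z$, and
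$\dim\Hom(G_b,E_a)\geq n_a$ for all $a$. Then, for general $b\in Z$, a
general map $G_b\to E$ is surjective and a general map
$E\to G_b\otimes K$ is a subbundle inclusion.
\end{proposition}

\begin{proof}
The part of $\HH(E)$ over $Z$ is irreducible of dimension at least
$\dim B$. By Proposition~\ref{prop:bad}, at its general point $\im\phi$
is a direct summand of $E$. A general element of
$\CC^{n_a}\otimes\Hom(G_b,E_a)$ is a tensor of rank $n_a$, so a general
$\phi$ factors through no proper summand. Thus $\phi$ is surjective.

The bundles $G_b^*\otimes K^{-1}$ form a versal family of level $m$ for
the slope $-d/r$ and a suitable $D$. The first part, applied to this
family and to $E^*$, says that the transpose of a general map
$E\to G_b\otimes K$ is surjective.
\end{proof}

Define $c:\Hom(G_b,G_b\otimes K)\to T_b^*B$ by
$c(\xi)(v)=\langle\tau_v,\xi\rangle$. By versality the kernel of $c$ is
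$H^0(K)\cdot\mathrm{id}$.

\begin{proposition}\label{prop:conormal}
Let $b\in Z$.
\begin{enumerate}
\item For all $\phi:G_b\to E$ and $\psi:E\to G_b\otimes K$, the covector
  $c(\psi\phi)$ is conormal to $Z$.
\item If $\xi$ and $\xi'$ have generic rank at most $r$ and
  $c(\xi)=c(\xi')$, then $\xi=\xi'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $c(\psi\phi)(v)=\langle\phi\tau_v,\psi\rangle$. The map $\phi$
extends along $Z$, so $\phi\tau_v=0$ for $v\in T_bZ$. This is (1). In
(2), $\xi-\xi'$ lies in $H^0(K)\cdot\mathrm{id}$ and has generic rank at
most $2r<\rk G_b$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}(1)]
Choose a bundle $E\oplus G'$ of level $m$ and a versal family containing
it. Let $\HH_0$ be the component of $\HH(E)$ through the projection
$E\oplus G'\to E$. By Proposition~\ref{prop:smooth} it has dimension
$\dim B$, and its general point is a surjection. Let $Z$ be a smooth
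dense open subset of the closure of the image of $\HH_0$ in $B$, on
which each $\dim\Hom(G_b,E_a)$ is constant. Put $n=\dim\Hom(G_b,E)$ for
$b\in Z$.

The part of $\HH(E)$ over $Z$ is irreducible and contains a dense open
subset of the component $\HH_0$, so its closure is $\HH_0$. Therefore
$\codim Z=n$. The existence of surjections $G_b\to E$ gives
$\dim\Hom(G_b,E_a)\geq n_a$. By Proposition~\ref{prop:general}, for
general $(b,p,q)$ the map $p$ is surjective and $q$ is a subbundle
inclusion. Write $G=G_b$.

The linear map $\psi\mapsto c(\psi p)$ on $\Hom(E,G\otimes K)$ is the
transpose of $v\mapsto p\tau_v$, so it is injective by
Proposition~\ref{prop:smooth}. It takes values in the conormal space of
$Z$, and both spaces have dimension $n$. Hence
\begin{equation}\label{eq:conormal}
  (T_bZ)^\perp=\{c(\psi p):\psi\in\Hom(E,G\otimes K)\}.
\end{equation}
Now take any $\phi\in\Hom(G,E)$. By Proposition~\ref{prop:conormal} and
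\eqref{eq:conormal}, $q\phi=\psi p$ for some $\psi$. Since $q$ is
injective, $\phi$ kills $\ker p$, and so $\phi\in(\End E)\,p$. It
follows that $n=\dim\End E$. Comparing dimensions, we also get
$\Hom(E,G\otimes K)=q\,(\End E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}(2)]
Let $W$ be the vector bundle over $Z$ of all triples $(b,p,q)$. It
suffices to show that the map $(b,p,q)\mapsto pq$ on $W$ has surjective
differential at a test triple. Write $G=G_b$ and $N=\ker p$, and regard
$q$ as a map $E\otimes K^{-1}\to G$.

Let $\Psi:E\otimes K^{-1}\to E$ be given. Cover $C$ by affine open sets
$C_1$ and $C_2$, and choose $q_i:E\otimes K^{-1}\to G$ over $C_i$ with
$pq_i=\Psi$. Over $C_1\cap C_2$ the difference $q_1-q_2$ takes values in
$N$. As $q$ is a subbundle inclusion, there is a map $\eta:G\to N$ over
$C_1\cap C_2$ with $\eta q=q_1-q_2$. By \eqref{eq:m} we have
$\rk N>\rk E$, so no fiber of $N$ is contained in that of $\im q$. The
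trace $\sHom(G/\im q,N)\to\OO_C$ is therefore surjective, and we may
adjust $\eta$ to be a traceless endomorphism of $G$.

Glue the trivial first order deformations of $G|_{C_2}$ and $G|_{C_1}$
by $1+\epsilon\eta$. Since
\[
  p(1+\epsilon\eta)=p,\qquad(1+\epsilon\eta)(q+\epsilon q_2)=q+\epsilon q_1,
\]
we obtain a deformation of $(G,p,q)$ with composite $pq+\epsilon\Psi$.
By versality the deformation of $G$ is induced by some $v\in T_bB$.
Because $p$ extends, $p\tau_v=0$, and so $v\in T_bZ$ by
\eqref{eq:conormal}. Thus the deformed triple is a tangent vector to
$W$, and it maps to $\Psi$.
\end{proof}

\section{Very ampleness on moduli of vector bundles}\label{sec:curves}
We first compute the leading term of the theta functions near a test
triple. Let $E\in U$ be polystable, and keep the notation of
Proposition~\ref{prop:luna}. We identify $\Hom(E,E\otimes K)=X^*$ with
$X$, letting $\Phi$ correspond to the point $y$ for which
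$\langle x,\Phi\rangle=\sum_\gamma\tr(x_\gamma y_\gamma^T)$.

\begin{proposition}\label{prop:leading}
Let $(G,p,q)$ be a test triple for $E$, and let $y$ correspond to $pq$.
There is a family $G_t$ of level $m$ over a smooth curve, with local
coordinate $t$ and $G_0=G$, such that the pullback of $\theta_{G_t}$ to
$Y$ has lowest homogeneous part a nonzero multiple of $\det(t+x*y)$.
\end{proposition}

\begin{proof}
For $u=(u_a)\in\End E$ put $\operatorname{Tr}u=\sum_a\tr u_a$. Place $G$
in a versal family. By Proposition~\ref{prop:smooth} there is a tangent
vector whose class $\tau$ satisfies
$\langle p\tau,qu\rangle=-\operatorname{Tr}u$ for all $u$. Let $G_t$ be
the restriction of the family to a smooth curve with this tangent
vector. By \eqref{eq:derivative}, the linear part of the matrix $M$ is
the bilinear form on $\End E$ given by
\begin{align*}
  (u,u')\longmapsto\langle x\,up-t\,up\,\tau,\ qu'\rangle
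  &=\langle u'xu,\,pq\rangle+t\operatorname{Tr}(u'u)\\
  &=\operatorname{Tr}\big(u'\cdot(t+x*y)u\big).
\end{align*}
Its determinant is a nonzero multiple of $\det(t+x*y)$. This is not the
zero polynomial, so it is the lowest homogeneous part of $\det M$.
\end{proof}

Points will be separated by orders of vanishing.

\begin{proposition}\label{prop:order}
Let $S$ be stable of slope $d/r$ and rank at most $r$, and let
$Z\subset B$ be the hypersurface given by Theorem~\ref{thm:test} for
$S$. For every polystable $E\in U$, the order of vanishing of
$b\mapsto\theta_{G_b}(E)$ along $Z$ is the multiplicity of $S$ in $E$.
\end{proposition}

\begin{proof}
By multiplicativity we may treat the stable summands of $E$ one at a
time. Let $b\in Z$ be general and $(G_b,p,q)$ a test triple for $S$. For
$S$ itself the matrix $M$ is $1$-by-$1$, vanishes on $Z$, and has
nonzero differential by Proposition~\ref{prop:smooth}. So it vanishes to
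order one.

Let $S'$ be any stable summand, and suppose that $\Hom(G_b,S')\neq0$ for
general $b\in Z$. After shrinking $Z$, Proposition~\ref{prop:general}
applies to $S'$. It gives a surjection $p':G_b\to S'$ and an injection
$q':S'\to G_b\otimes K$. The conormal line of $Z$ is spanned by $c(qp)$,
so Proposition~\ref{prop:conormal} shows that $q'p'$ is a scalar
multiple of $qp$. The scalar is nonzero, since $q'p'\neq0$. Taking
images gives $S'\cong S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
Let $E\in U$. Setting $x=0$ in Proposition~\ref{prop:leading} shows that
$\theta_{G_t}(E)\neq0$ for general $t$. Hence the theta functions of
level $m$ define a morphism from $U$ to projective space. As $U$ is
projective, it remains to check that this morphism is injective on
points and on tangent spaces.

If $E$ and $E'$ have the same image, then by \eqref{eq:seesaw} the
functions $\theta_{G_b}(E)$ and $\theta_{G_b}(E')$ are proportional in
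every family. By Proposition~\ref{prop:order} each stable bundle has the
same multiplicity in $E$ as in $E'$, so $E\cong E'$.

Let $\partial\neq0$ be a tangent vector at $E$, and let $s$ be a theta
function with $s(E)\neq0$. By Proposition~\ref{prop:luna} we may view
$\partial$ as a tangent vector to $X/\!/A$ at the origin. By
Theorem~\ref{thm:test}(2) there is a test triple whose point $y$ lies in
the open set of Proposition~\ref{prop:criterion}. Let $G_t$ be the
family given by Proposition~\ref{prop:leading}. Applying
Proposition~\ref{prop:criterion} to $\vartheta=\theta_{G_t}/s$ and using
\eqref{eq:seesaw}, we find
\[
  0\neq\partial\vartheta=\sum_ic_i(t)\,\partial(s_i/s).
\]
So some $\partial(s_i/s)$ is nonzero.
\end{proof}

\section{Very ampleness on quiver moduli}\label{sec:quivers}
We now carry the argument over to quivers. For a representation $I$ write
$\sigma(I)=\sum_i\sigma_i\dim I_i$. A representation $E$ with
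$\sigma(E)=0$ is semistable if $\sigma(I)\leq0$ for all
subrepresentations $I$ \cite{Ki}. The description of polystable objects
in Section~\ref{sec:background} holds in this setting, and so does
Proposition~\ref{prop:luna} \cite{AL}. We may delete the vertices with
$\beta_i=0$.

The space $\SI(Q,\beta)_{m\sigma}$ is spanned by the determinants of the
maps
\[
  \bigoplus_{\sigma_i>0}E_i^{\oplus m\sigma_i}\longrightarrow
  \bigoplus_{\sigma_j<0}E_j^{\oplus m|\sigma_j|}
\]
whose blocks are linear combinations of paths \cite{DW,DZ,SV}. (Those
papers also allow a summand to occur on both sides, but such a summand
splits off from a general map.) Consider the quiver with a source for
each $i$ with $\sigma_i>0$, a sink for each $j$ with $\sigma_j<0$, and
an arrow for each path of $Q$ from such an $i$ to such a $j$. Its
semi-invariants of weight $m\sigma$ pull back onto those of $Q$ for
every $m$, so $\MM(Q,\beta,\sigma)$ is a closed subvariety of its moduli
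space. We may therefore assume that $Q$ has this bipartite form. The
letter $i$ will always denote a source, $j$ a sink, and $\alpha:i\to j$
an arrow.

Let $m$ satisfy the hypothesis of Theorem~\ref{thm:b}. Then
$m\geq\beta_i$, because $\beta_i^2/4\geq\beta_i-1$. Put
\[
  F_i=\CC^{m\sigma_i},\qquad F_j=\CC^{m|\sigma_j|},\qquad
  B=\bigoplus_{\alpha:i\to j}\Hom(F_j,F_i).
\]
For $f\in B$ and a representation $E$, define a pairing between
$\bigoplus_i\Hom(F_i,E_i)$ and $\bigoplus_j\Hom(E_j,F_j)$ by
\[
  [\phi,\psi]_{E,f}=\sum_{\alpha:i\to j}\tr(\psi_jE_\alpha\phi_if_\alpha).
\]
Write $L(f,E)$ and $R(f,E)$ for its left and right kernels. When
$\sigma(E)=0$ they have the same dimension, and the determinant
$\theta_f(E)$ of the pairing is a semi-invariant of weight $m\sigma$.
Finally let
\[
  c(\phi,\psi)=(\psi_jE_\alpha\phi_i)_\alpha\in B^* .
\]

Let $E=\bigoplus_a\CC^{n_a}\otimes E_a$ be nonzero and polystable, of
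dimension vector at most $\beta$. By semistability, each $E_j$ is
spanned by the images of the arrows into it, and the arrows out of each
$E_i$ have no common kernel. A \emph{test triple} $(f,p,q)$ now consists
of $f\in B$, $p\in L(f,E)$ with all $p_i$ surjective, and $q\in R(f,E)$
with all $q_j$ injective, such that $L(f,E)=(\End E)\,p$ and
$R(f,E)=q\,(\End E)$. The dual of $\Ext^1(E,E)$ is the space of tuples
$\Phi_\alpha:E_j\to E_i$ satisfying, for all $i$ and $j$,
\begin{equation}\label{eq:extdual}
  \sum_{\alpha\text{ into }j}E_\alpha\Phi_\alpha=0,\qquad
  \sum_{\alpha\text{ out of }i}\Phi_\alpha E_\alpha=0 .
\end{equation}
It contains $pfq=(p_if_\alpha q_j)_\alpha$.

\begin{proposition}\label{prop:quiver}
Let $E$ be as above.
\begin{enumerate}
\item Let $Z\subset B$ be smooth, irreducible and locally closed, with
  each $\dim L(f,E_a)$ constant on $Z$ and at least $n_a$. Suppose that
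  $\dim L(f,E)\geq\codim Z$. Then, for general $f\in Z$, a general
  $p\in L(f,E)$ has all $p_i$ surjective and a general $q\in R(f,E)$ has
  all $q_j$ injective.
\item There is such a $Z$, of codimension $\dim\End E$, over which the
  general $(f,p,q)$ is a test triple.
\item The elements $pfq$ of test triples are Zariski dense in
  $\Ext^1(E,E)^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\HH$ be the set of pairs $(f,\phi)$ with $\phi\in L(f,E)$. Given
$\phi$, let $I\subset E$ be the subrepresentation generated by the
images of the $\phi_i$. The condition $\phi\in L(f,E)$ reads
$\sum_{\alpha\text{ into }j}E_\alpha\phi_if_\alpha=0$ for all $j$. It
imposes exactly $\sum_j\dim F_j\dim I_j$ independent linear conditions
on $f$. The $\phi$ for which $I$ has a given dimension vector form a set
of dimension at most $\sum_i(\beta_i^2/4+\dim F_i\dim I_i)$. The
corresponding part of $\HH$ thus has dimension at most
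\[
  \dim B+\tfrac14\sum_i\beta_i^2+m\,\sigma(I).
\]
This is less than $\dim B$ unless $\sigma(I)=0$, that is, unless $I$ is
a direct summand of $E$. In the situation of (1), the part of $\HH$ over
$Z$ is irreducible of dimension at least $\dim B$, and its general point
factors through no proper summand. So $I=E$ there. The statement on $q$
follows by transposing all maps, which exchanges sources and sinks.

For (2), the pairs with all $\phi_i$ surjective form an irreducible open
subset of $\HH$ of dimension $\dim B$. It is nonempty because
$m\geq\beta_i$. Let $Z$ be a smooth dense open subset of the closure of
its image in $B$, on which each $\dim L(f,E_a)$ is constant. As in the
proof of Theorem~\ref{thm:test}(1), $\codim Z=\dim L(f,E)$ and
$\dim L(f,E_a)\geq n_a$. So (1) applies. Fix a general $(f,p,q)$.

Elements of $L(f,E)$ extend along $Z$, so $c(\phi,\psi)$ is conormal to
$Z$ for all $\phi\in L(f,E)$ and $\psi\in R(f,E)$. The map
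$\psi\mapsto c(p,\psi)$ is injective, so it sends $R(f,E)$ onto the
conormal space. Hence for any $\phi\in L(f,E)$ there is a $\psi$ with
\[
  q_jE_\alpha\phi_i=\psi_jE_\alpha p_i\qquad\text{for all }\alpha .
\]
These equations show that $\phi_i$ kills $\ker p_i$ and that
$\im\psi_j\subset\im q_j$. Writing $\phi_i=u_ip_i$ and $\psi_j=q_ju_j$,
we get $E_\alpha u_i=u_jE_\alpha$. Thus $L(f,E)=(\End E)\,p$. The maps
$u\mapsto up$ and $u\mapsto qu$ are injective on $\End E$, so comparing
dimensions finishes the proof of (2).

For (3), keep $p$ and $q$ fixed. Let $B'$ be the linear space of $f'$
with $p\in L(f',E)$ and $q\in R(f',E)$. It contains $f$, so by
semicontinuity $(f',p,q)$ is a test triple for general $f'\in B'$.
Choose right inverses $p_i'$ of the $p_i$ and left inverses $q_j'$ of
the $q_j$. If $\Phi$ satisfies \eqref{eq:extdual}, then
$f'=(p_i'\Phi_\alpha q_j')_\alpha$ lies in $B'$ and $pf'q=\Phi$. So the
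linear map $f'\mapsto pf'q$ from $B'$ to $\Ext^1(E,E)^*$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:b}]
Let $E$ be polystable of dimension vector $\beta$, and let $(f,p,q)$ be
a test triple. Since $u\mapsto c(p,qu)$ is injective, there is a
$\tau\in B$ with $c(p,qu)(\tau)=\operatorname{Tr}u$ for all
$u\in\End E$. To first order in $(x,t)$,
\[
  [up,qu']_{E+x,\,f+t\tau}=\langle u'xu,\,pfq\rangle+t\operatorname{Tr}(u'u).
\]
This is the linear part of the pairing restricted to its two kernels. As
in Proposition~\ref{prop:leading}, the lowest homogeneous part of
$\theta_{f+t\tau}$ on a Luna slice at $E$ is therefore a nonzero
multiple of $\det(t+x*y)$, where $y$ corresponds to $pfq$. Setting $x=0$
shows that $E$ is not a base point. Propositions~\ref{prop:criterion}
and~\ref{prop:quiver}(3) show that the resulting morphism is injective
on the tangent space at $E$.

To separate points, let $S$ be stable of dimension vector at most
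$\beta$, and let $Z$ be the hypersurface of
Proposition~\ref{prop:quiver}(2) for $S$. At a general point of $Z$ the
differential of $f\mapsto\theta_f(S)$ is a nonzero multiple of $c(p,q)$,
so this function vanishes to order one along $Z$. Suppose that
$\theta_f(S')$ vanishes on $Z$ for a stable $S'$ of dimension vector at
most $\beta$. By Proposition~\ref{prop:quiver}(1) there are surjections
$p_i'$ and injections $q_j'$ such that $(q_j'S'_\alpha p_i')_\alpha$ is
conormal to $Z$. It is then a nonzero multiple of
$(q_jS_\alpha p_i)_\alpha$. Regard these two tuples as representations
of $Q$ on the spaces $F_i$ and $F_j$. They are isomorphic, and they are
the direct sums of $S'$ and of $S$, respectively, with simple
representations. Both $S$ and $S'$ are indecomposable and neither is
simple, so $S'\cong S$ by the Krull--Schmidt theorem.

The order of vanishing of $f\mapsto\theta_f(E)$ along $Z$ is therefore
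the multiplicity of $S$ in $E$. Hence this function, up to a scalar,
determines $E$.
\end{proof}

\section{Consequences for matrix semi-invariants}\label{sec:matrix}
Let $\SL_n\times\SL_n$ act on tuples $(X_0,\dots,X_\ell)$ of
$n$-by-$n$ matrices by left and right multiplication. The invariant ring
is $\mathcal R=\bigoplus_m\mathcal R_m$, where $\mathcal R_m$ consists
of the invariants of degree $mn$. It is spanned by the determinants
$\det(\sum_kX_k\otimes T_k)$ with $T_k\in\Mat_m$. This is the case of
Theorem~\ref{thm:b} with two vertices, $\beta=(n,n)$ and
$\sigma=(1,-1)$. So $\mathcal R_m$ embeds
$\MM=\operatorname{Proj}\mathcal R$ for all $m>n^2/4$.

\begin{corollary}
If two tuples are distinguished by some invariant, then they are
distinguished by one of degree at most $n(\lfloor n^2/4\rfloor+2)$.
\end{corollary}

The bound of Derksen and Makam \cite{DM2} in characteristic zero has
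order $n^3\log n$.

\begin{proof}
Let $m=\lfloor n^2/4\rfloor+1$, and suppose that $\mathcal R_m$ and
$\mathcal R_{m+1}$ do not distinguish $X$ from $X'$. Neither space has
base points on $\MM$. So either both tuples lie in the null cone, and we
are done, or both are semistable and define the same point of $\MM$. In
the second case there is a scalar $\lambda$ with
$s(X')=\lambda^ks(X)$ for all $k$ and all $s\in\mathcal R_k$. Then
$\lambda^m=\lambda^{m+1}=1$, so $\lambda=1$.
\end{proof}

On the affine open set $\MM^\circ$ where $\det X_0\neq0$, the exact
threshold can be found.

\begin{proposition}\label{prop:sharp}
Assume $\ell\geq2n-1$ and $m\geq1$. Then $\mathcal R_m$ embeds
$\MM^\circ$ if and only if $m\geq n$.
\end{proposition}

\begin{proof}
Normalizing $X_0=1$ identifies $\MM^\circ$ with the quotient of
$\Mat_n^\ell$ by conjugation. We may take $T_0$ invertible in the
spanning set of $\mathcal R_m$, so $\mathcal R_m/(\det X_0)^m$ is
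spanned by the functions
\[
  \Delta_T=\det\Big(1+\sum_{k\geq1}X_k\otimes T_k\Big),\qquad T_k\in\Mat_m .
\]
Their span contains their homogeneous components. If $m\geq n$ these
generate the coordinate ring of $\MM^\circ$, by Theorem~\ref{thm:c}.

Suppose that $m<n$. The algebra $(\bigwedge\Mat_n^*)^{\GL_n}$ is an
exterior algebra on the forms
\[
  \omega_k=\sum_{\pi\in S_k}\operatorname{sgn}(\pi)\tr(X_{\pi(1)}\cdots X_{\pi(k)}),
  \qquad k=1,3,\dots,2n-1;
\]
see \cite{Ko}. Given a conjugation invariant, take its part that is
multilinear in $X_1,\dots,X_{2n-1}$ and free of the other matrices,
antisymmetrize, and extract the coefficient of the generator
$\omega_{2n-1}$. This defines a nonzero functional $\partial$ that kills
$1$ and $\mm^2$, hence a nonzero tangent vector at the origin. By
Newton's identities $\partial\Delta_T$ is a multiple of
$\omega_{2n-1}(T_1,\dots,T_{2n-1})$. Since $2n-1\geq2m$, this vanishes
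by the Amitsur--Levitzki theorem.
\end{proof}

For $\ell\geq2n-1$, the least $m$ for which $\mathcal R_m$ embeds $\MM$
therefore lies between $n$ and $\lfloor n^2/4\rfloor+1$. The two bounds
agree for $n\leq3$, so Theorem~\ref{thm:b} is sharp in those cases. We
have not been able to close the gap for larger $n$.

\begin{conjecture}
For all $n$ and $\ell$, the space $\mathcal R_m$ embeds $\MM$ whenever
$m\geq n$.
\end{conjecture}

\end{document}
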